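\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Hdg}{\operatorname{Hdg}}
\newcommand{\Alg}{\operatorname{Alg}}
\newcommand{\Div}{\operatorname{Div}}
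\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\ot}{\otimes}

\title[Divided powers and the integral Hodge conjecture]{Divided Powers and the Integral Hodge Conjecture\\ for Products of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the integral Hodge conjecture, in every codimension, for all products of powers of very general Jacobians and of elliptic curves with complex multiplication, and for the moduli spaces of stable bundles of coprime rank and degree on a very general curve. We also prove the integral Tate conjecture for all products of elliptic curves over $\Fb_p$.

The proofs rest on the divided-power description of exterior invariants due to De Concini and Procesi, which we extend to groups that act only after tensoring with $\Q$.

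The extension applies to arbitrary varieties. If the rational Hodge conjecture holds for all powers of a variety, then the integral one holds for all of them after inverting a single integer.
\end{abstract}

\maketitle

\noindent\textbf{Keywords.} Integral Hodge conjecture; integral Tate conjecture; exterior invariants; divided powers; standard tableaux; moduli of vector bundles.

\tableofcontents

\section*{Introduction}

The rational Hodge conjecture for powers of a very general Jacobian, and for products of elliptic curves, is a classical application of invariant theory. The Hodge classes are the invariants of a group acting on an exterior algebra, and over $\Q$ they are generated in degree two; see \cite{Gordon,MZ}.

Much less is known over $\Z$. Beckmann and de Gaay Fortman \cite{BdGF} proved the integral Hodge conjecture for one-cycles on products of Jacobians. Engel, de Gaay Fortman and Schreieder \cite{EGFS} showed that it fails on a very general principally polarized abelian variety of dimension at least four. Kahn \cite{Kahn} studies the \'etale motivic version. On products of Jacobians the codimensions between divisors and curves have, as far as we know, remained open, except where the Hodge classes can be listed by hand, as on a single very general Jacobian.\smallskip

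Let $A$ be an abelian variety and $L=H^1(A,\Z)$. Then
\[
 H^*(A^m,\Z)=\ext(L\ot\Z^m).
\]
Divisors do not generate the integral Hodge classes, since the divided powers $D^{[k]}=D^k/k!$ of a divisor class are integral. De Concini and Procesi \cite{DP} have shown that, for a unimodular symplectic lattice, these divided powers are all that is missing. They use standard tableaux to prove that the divided powers span a direct summand, and then compare ranks.\smallskip

A Hodge group is given only over $\Q$, and it need not have a reductive integral model acting on $L$. We therefore put their idea in a form that needs no such model. Theorem~\ref{thm:lift} reduces the invariants of all the algebras $\ext(L\ot\Z^m)$ to those of a single commutative ring, which remains a domain modulo every prime. Divided powers carry its generators back to the exterior algebra.

Our main result is Theorem~\ref{thm:main}. It implies the integral Hodge conjecture, in all codimensions, for
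\[
 J(C_1)^{m_1}\times\dots\times J(C_s)^{m_s}\times E_1\times\dots\times E_n ,
\]
where the $J(C_i)$ are pairwise non-isogenous Jacobians with full symplectic Hodge group and the $E_j$ are arbitrary elliptic curves with complex multiplication. It also covers the powers of Jacobian surfaces with real multiplication by any order. Over $\Fb_p$ we obtain the integral form of Spiess's theorem \cite{Spiess} on products of elliptic curves (Theorem~\ref{thm:tate}).\smallskip

There are two applications beyond abelian varieties. For any variety whose powers satisfy the rational Hodge conjecture, only finitely many primes occur in the denominators, for all powers together (Theorem~\ref{thm:uniform}). The integral Hodge conjecture holds for the moduli spaces of stable bundles of coprime rank and degree on a very general curve (Theorem~\ref{thm:moduli}). With rational coefficients the latter is due to Biswas and Narasimhan \cite{BN}; see also \cite{Arapura,dB}.\smallskip

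We do not settle the conjecture for all complex products of elliptic curves. In the last section we show that four isogenous curves without complex multiplication can carry classes of a new kind. We prove the conjecture for every product of elliptic curves in codimension two and in dimension two, and state what remains.

\part{Recollections}

\section{Hodge classes}

\subsection{The integral conjecture}
Varieties are smooth, projective and complex unless otherwise stated. We write $\Alg(Y)\subseteq\Hdg(Y)\subseteq H^*(Y,\Z)$ for the rings of algebraic classes and of integral Hodge classes. Throughout, $R$ denotes $\Z$ or $\Z[1/N]$. The \emph{integral Hodge conjecture holds for $Y$ over $R$} if $\Alg(Y)\ot R=\Hdg(Y)\ot R$. If no ring is mentioned, then $R=\Z$.

In degree two the conjecture is Lefschetz's theorem. Algebraic classes and Hodge classes are both preserved by pull-back and push-forward. Hence the conjecture passes from a product to its factors, and it holds for the projectivization of a vector bundle if and only if it holds for the base.

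A \emph{lattice} is a free abelian group of finite rank. An element of a lattice is \emph{primitive} if it is nonzero modulo every prime. If an algebraic group $G$ over $\Q$ acts on $M_\Q=M\ot\Q$, we put
\[
 M^G:=M\cap (M_\Q)^G .
\]
This is a direct summand of $M$. A direct summand is determined by its rational span, and a tensor product of direct summands is a direct summand.

The \emph{Hodge group} of $Y$ is a connected reductive group over $\Q$ acting on each $H^i(Y,\Q)$. Its invariants in $H^*(Y^m,\Q)$ are the rational Hodge classes.

\subsection{Abelian varieties}
If $A$ is an abelian variety with Hodge group $G$ and $L=H^1(A,\Z)$, then
\begin{equation}\label{eq:hdg}
 \Hdg(A^m)=\ext(L\ot\Z^m)^G .
\end{equation}
For $D\in\ext^2L$ the elements $D^{[k]}$ lie in $\ext L$, and
\begin{equation}\label{eq:binom}
 (D+D')^{[k]}=\sum_{i=0}^k D^{[i]}D'^{[k-i]},\qquad (aD)^{[k]}=a^kD^{[k]} .
\end{equation}
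We denote by $\Div(A)\subseteq\Hdg(A)$ the subring generated by the divided powers of divisor classes.

If $\theta$ is a principal polarization and $g=\dim A$, then $\theta^{[g-1]}$ is called the \emph{minimal class}. It is algebraic when $g\le2$, and on a Jacobian it is the class of the curve. The following is part of \cite[Theorem 1.1]{BdGF} and the remark after it. Its proof uses the work of Moonen and Polishchuk \cite{MP}.

\begin{theorem}\label{thm:BdGF}
Let $X$ be a product of principally polarized abelian varieties whose minimal classes are algebraic. Then $\Div(X)\subseteq\Alg(X)$.
\end{theorem}

The Hodge group is the full symplectic group for the Jacobian of a very general curve. The same holds whenever $\End(A)=\Z$ and $g$ is odd or equal to $2$ \cite{Ribet,MZ}. If $A$ is a surface and $\End(A)\ot\Q$ is a real quadratic field or $\Q\times\Q$, then $G_\C=\SL_2\times\SL_2$, acting on $L_\C=\C^2\oplus\C^2$ \cite{MZ}.

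One says that $A$ has \emph{property} (D) if the rational Hodge ring of each power of $A$ is generated by divisors. We shall need the following results of Imai and Hazama; see \cite[(3.9) and (3.2)]{MZ}.

\begin{theorem}\label{thm:IH}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item A product of pairwise non-isogenous elliptic curves has property \textnormal{(D)}, and its Hodge group is the product of those of the factors.
\item Let $A,A'$ have property \textnormal{(D)}, with $\Hom(A,A')=0$. Assume that $A$ has no simple factor of Albert type \textnormal{IV}, and that $A'$ either has none or is of CM type. Then $A\times A'$ has property \textnormal{(D)}, and its Hodge group is the product of those of $A$ and $A'$.
\end{enumerate}
\end{theorem}

\section{Schur modules and polarizations}

\subsection{The flag algebra}
Fix a lattice $L=L_1\oplus\dots\oplus L_s$ of rank $n$, and put
\[
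 \cE_m=\ext(L\ot\Z^m).
\]
Except in Proposition~\ref{prop:three} we shall have $s=1$.

A \emph{shape} $\lambda$ is a finite list of rows, taken up to order. The $j$th row has a colour $c_j\in\{1,\dots,s\}$ and a length $l_j$ with $1\le l_j\le\rk L_{c_j}$. For $s=1$ a shape is a partition. If $\lambda$ has $k$ rows, set
\[
 \ext^\lambda=\ext^{l_1}L_{c_1}\ot\dots\ot\ext^{l_k}L_{c_k}\subset\cE_k ,
\]
where the $j$th factor lies in the exterior algebra of the $j$th copy of $L$.

Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\Z^n$. Send $v_1\wedge\dots\wedge v_l$ to the minor $\det(v_i\ot\epsilon_j)_{1\le i,j\le l}$ in the polynomial ring $\Sym(L\ot\Z^n)$. Multiplying over the rows gives a map $\pi:\ext^\lambda\to\Sym(L\ot\Z^n)$, whose image we denote by $\nabla_\lambda$. For $s=1$ this is the Schur module. In general it is a tensor product of Schur modules, one for each colour. We have
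\begin{equation}\label{eq:pimult}
 \pi(y\ot y')=\pi(y)\pi(y').
\end{equation}
Thus the \emph{flag algebra} $\cC=\bigoplus_\lambda\nabla_\lambda$ is a finitely generated ring, graded by shapes.

The standard tableaux form a basis of $\nabla_\lambda$, and they remain linearly independent in the polynomial ring over any field \cite[II.2]{ABW}. Therefore $\cC\ot K$ embeds in a polynomial ring, which gives the following.

\begin{lemma}\label{lem:gauss}
For every field $K$ the ring $\cC\ot K$ is a domain. In particular, a product of primitive homogeneous elements of $\cC$ is primitive.
\end{lemma}

\subsection{The generating series}
Let $u=(u_{ij})$ be an $m\times k$ matrix of commuting indeterminates. It induces a ring homomorphism $\ext(1\ot u):\cE_k\to\cE_m\ot\Z[u_{ij}]$. For $y\in\cE_k$ write
\begin{equation}\label{eq:series}
 \ext(1\ot u)(y)=\sum_\alpha u^\alpha y_\alpha .
\end{equation}
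We call the elements $y_\alpha\in\cE_m$ the \emph{polarizations} of $y$. Up to signs, $\ext(1\ot u)$ is the series $\operatorname{Exp}(\sum u_{ij}t_{ij})$ of \cite{DP}, read as an operator. The map $y\mapsto y_\alpha$ is then the divided-power monomial $t^{[\alpha]}$ in the basic contractions.

Let $y\in\ext^\lambda$ and $y'\in\ext^\mu$. In $y\ot y'$ the two factors involve disjoint sets of columns of $u$. Hence \emph{each polarization of $y\ot y'$ is, up to sign, a polarization of $y$ times a polarization of $y'$}. Reordering the rows of a shape only permutes the polarizations and changes signs.

\subsection{The standard filtration}
Put $\Gamma^\lambda=\Gamma^{l_1}\Z^m\ot\dots\ot\Gamma^{l_k}\Z^m$, where $\Gamma^l$ denotes the $l$th divided power. It has the basis $z^{[\alpha]}$ dual to the monomials $u^\alpha$ of degree $l_j$ in the $j$th column. Define
\[
 \beta_\lambda:\ext^\lambda\ot\Gamma^\lambda\longrightarrow\cE_m,\qquad \beta_\lambda(y\ot z^{[\alpha]})=y_\alpha .
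\]

\begin{theorem}[Akin, Buchsbaum and Weyman]\label{thm:ABW}
There are a chain $0=F_0\subseteq F_1\subseteq\dots\subseteq F_t=\cE_m$ and shapes $\lambda(1),\dots,\lambda(t)$ with the following properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $F_j=F_{j-1}+\operatorname{im}\beta_{\lambda(j)}$.
\item There is a free quotient $\Delta_j$ of $\Gamma^{\lambda(j)}$ such that $\beta_{\lambda(j)}$ induces an isomorphism $\nabla_{\lambda(j)}\ot\Delta_j\simeq F_j/F_{j-1}$.
\end{enumerate}
\end{theorem}

For $s=1$ this is the exterior Cauchy filtration of \cite[III.2]{ABW}, and $\Delta_j$ is a Weyl module. For several colours, take the tensor product of these filtrations and order it lexicographically. All successive quotients are free, so the new quotients are the tensor products of the old ones.

\part{Invariants of lattices}

\section{A lifting theorem}
Let $G$ be an algebraic group over $\Q$ acting on each $L_c\ot\Q$. We assume nothing about the position of the lattices. The maps $\pi$ and $y\mapsto y_\alpha$ are $G$-equivariant over $\Q$, so they send invariants to invariants.

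\begin{theorem}\label{thm:lift}
Let $\mathcal Y$ be a set of invariants, each lying in some $\ext^\lambda$. Assume that $\pi(\mathcal Y)$ generates the $R$-algebra $\cC^G\ot R$. Then, for every $m$, the polarizations of the elements of $\mathcal Y$ generate the $R$-algebra $\cE_m^G\ot R$.
\end{theorem}

\begin{proof}
We tensor all lattices with $R$ and omit it from the notation. Let $B\subseteq\cE_m^G$ be the subalgebra generated by the polarizations. We show by induction on $j$ that every invariant $x\in F_j$ lies in $B$. For $j=0$ there is nothing to prove.

Put $\lambda=\lambda(j)$. The group $G$ acts trivially on the free module $\Delta_j$, so the class of $x$ in $F_j/F_{j-1}$ belongs to $\nabla_\lambda^G\ot\Delta_j$. By the hypothesis and \eqref{eq:pimult}, the module $\nabla_\lambda^G$ is spanned by elements $\pi(y)$, where $y\in\ext^\lambda$ is a tensor product of elements of $\mathcal Y$. Since $\Delta_j$ is a quotient of $\Gamma^\lambda$, there are such products $y_i$ and elements $z_i\in\Gamma^\lambda$ with
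\[
 x'=x-\sum_i\beta_\lambda(y_i\ot z_i)\in F_{j-1}.
\]
Each $\beta_\lambda(y_i\ot z_i)$ is a linear combination of polarizations of $y_i$. These are, up to sign, products of polarizations of elements of $\mathcal Y$, so they lie in $B$. Thus $x'$ is invariant. By induction $x'\in B$, and hence $x\in B$.
\end{proof}

\begin{remark}
In characteristic zero the passage to $\cC$ goes back to the Capelli--Deruyts expansion \cite{Weyl}; for its use in positive characteristic see \cite{Grosshans}. What matters here is that the generators are required to lift to invariants. This replaces the exactness of invariants along a good filtration, which is used in \cite{DP} and needs a reductive integral model.
\end{remark}

\section{The symplectic group and two related cases}

\subsection{An arbitrary alternating form}
Let $L$ have rank $2g$, and let $G=\Sp(L_\Q)$ be the stabilizer of a nondegenerate element $\theta\in\ext^2L$. In a suitable basis,
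\begin{equation}\label{eq:type}
 \theta=\sum_{i=1}^g d_i\,e_i\wedge f_i,\qquad d_1\mid d_2\mid\dots\mid d_g,\quad d_i>0.
\end{equation}
For $1\le k\le g$, the element $\theta_k=\theta^{[k]}/(d_1\cdots d_k)$ is a primitive invariant in $\ext^{2k}L$.

\begin{proposition}\label{prop:sp}
The ring $\cE_m^G$ is generated by the polarizations of $\theta_1,\dots,\theta_g$.
\end{proposition}

\begin{proof}
By the classical branching rule, $\nabla_\lambda^G$ has rank one if all rows of $\lambda$ have even length, and is zero otherwise. For $\lambda=(2k_1,2k_2,\dots)$ it contains $\pi(\theta_{k_1})\pi(\theta_{k_2})\cdots$. This element is primitive by Lemma~\ref{lem:gauss}, so it is a generator. Now apply Theorem~\ref{thm:lift}.
\end{proof}

When all $d_i=1$, this recovers the symplectic generation theorem of \cite{DP}.

\subsection{Forms of $\SL_2\times\SL_2$}

\begin{proposition}\label{prop:rm}
Let $L$ have rank four, and assume that $G_\C=\SL_2\times\SL_2$ acts on $L_\C=\C^2\oplus\C^2$. Then $\cE_m^G$ is generated by the polarizations of the invariants in $\ext^2L$, in $\ext^4L$ and in $\ext^3L\ot L$.
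\end{proposition}

\begin{proof}
Let $n_i$ be the number of rows of length $i$ in $\lambda$. The highest weight $\mu$ of $\nabla_\lambda$ satisfies $n_i=\mu_i-\mu_{i+1}$. The rank of $\nabla_\lambda^G$ is the sum over $a,b\ge0$ of the coefficients of the Schur function $s_\mu$ in $s_{(a,a)}s_{(b,b)}$. For $a\ge b$ the Littlewood--Richardson rule gives
\[
 s_{(a,a)}s_{(b,b)}=\sum_{b\ge c\ge c'\ge0}s_{(a+c,\,a+c',\,b-c',\,b-c)} .
\]
So the rank is zero unless $n_1=n_3$. If $n_1=n_3$, each value $a-b=n_2,n_2-2,\dots,-n_2$ contributes once, and the rank is $n_2+1$.

Choose a basis $\xi,\eta$ of $\nabla_{(2)}^G$, a generator $\delta$ of $\nabla_{(4)}$, and a generator $\tau$ of $\nabla_{(3,1)}^G$. The $n_2+1$ invariants
\[
 \tau^{n_1}\delta^{n_4}\xi^i\eta^{n_2-i},\qquad 0\le i\le n_2,
\]
are linearly independent over every algebraically closed field $K$. Indeed, a nontrivial linear combination of them is a product of copies of $\tau$, copies of $\delta$, and nontrivial linear combinations of $\xi,\eta$, with a nonzero coefficient. All these factors are nonzero in the domain $\cC\ot K$. Hence the displayed invariants span a direct summand of rank $n_2+1$, which must be $\nabla_\lambda^G$.

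It remains to lift the generators. On shapes with one row $\pi$ is an isomorphism, so $\xi,\eta,\delta$ lift. The surjection $\pi:\ext^3L\ot L\to\nabla_{(3,1)}$ has a kernel of rank one, on which the semisimple group $G$ acts trivially. By complete reducibility over $\Q$, any preimage of $\tau$ is invariant. Theorem~\ref{thm:lift} applies.
\end{proof}

\subsection{Three lattices in a plane}

\begin{proposition}\label{prop:three}
Let $L_1,L_2,L_3$ be lattices of rank two in a rational plane $V$. Put $L=L_1\oplus L_2\oplus L_3$ and $G=\SL(V)$. Then $\cE_m^G$ is generated in degree two.
\end{proposition}

\begin{proof}
Let $\delta_i$ generate $\ext^2L_i$, and for $i<j$ let $\omega_{ij}$ generate $(L_i\ot L_j)^G$. With three colours, the flag algebra is $\Sym(L)[\delta_1,\delta_2,\delta_3]$. By the First Fundamental Theorem, its rational invariants are generated by the images of these six elements. Distinct monomials in them have distinct shapes, and each monomial is primitive by Lemma~\ref{lem:gauss}. So they generate $\cC^G$, and Theorem~\ref{thm:lift} applies.
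\end{proof}

\section{Tori of rank one}
For a torus the number of lattices is unrestricted. As in \cite{DP}, we obtain a direct summand by exhibiting a unimodular matrix of coefficients.

\begin{proposition}\label{prop:torus}
Let $V$ be a plane over $\Q$, let $T\subset\SL(V)$ be a maximal torus, and let $L_1,\dots,L_n\subset V$ be lattices of rank two. Then $(L_1\ot\dots\ot L_n)^T$ is spanned by the subgroups
\[
 \bigotimes_{\{i,j\}\in\mathfrak m}(L_i\ot L_j)^T,
\]
where $\mathfrak m$ runs over the perfect matchings of $\{1,\dots,n\}$. The same holds with $\Q_\ell,\Z_\ell$ in place of $\Q,\Z$.
\end{proposition}

\begin{proof}
Since $-1\in T$, we may assume $n=2k$. The invariants then have rank $\binom nk$. They are the kernel of a generator of the Lie algebra of $T$, so their formation commutes with flat extension of scalars. It is therefore enough to prove the statement over the valuation ring $\mathfrak o$ of a finite extension of $\Q_\ell$ which splits $T$, for each prime $\ell$.

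Let $e,f$ be a basis of eigenvectors of $T$. We may move each $L_i$ by its own diagonal matrix, since such matrices commute with $T$. Every lattice has a basis $ae,\ be+cf$, and we may take $a=1$. If $b\in\mathfrak o$, we change the second basis vector so that $b=-1$. Thus $b^{-1}\in\mathfrak o$ in all cases. After rescaling $f$ we may take $c=-b$.

Writing $e_i,f_i$ for the copies of $e,f$ in the $i$th factor, we have reduced to the case where $L_i$ has a basis $e_i,w_i$ with
\[
 f_i=e_i+r_iw_i,\qquad 0\ne r_i\in\mathfrak o .
\]
Number the lattices so that $r_j$ divides $r_i$ for $i<j$. For $i<j$ we then have two integral invariants
\[
 a_{ij}=e_if_j=e_ie_j+r_j\,e_iw_j,\qquad
 b_{ij}=\frac{e_if_j-f_ie_j}{r_j}=e_iw_j-\frac{r_i}{r_j}\,w_ie_j .
\]

Call $I\subseteq\{1,\dots,n\}$ \emph{admissible} if $|I\cap\{1,\dots,j\}|\le j/2$ for all $j$. By the reflection principle, there are $\binom nh-\binom n{h-1}$ admissible sets of each size $h\le k$. Their total number is $\binom nk$.

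Let $I$ be admissible. Its $h$th element is preceded by at least $h$ indices outside $I$. So we can match the elements $j\in I$ with distinct smaller indices $i\notin I$. Match the remaining indices in any way. Let $x_I$ be the product of the $b_{ij}$ over the pairs of the first kind and of the $a_{ij}$ over the others.

The monomials $w_J=\prod_{i\in J}w_i\prod_{i\notin J}e_i$ form a basis of the tensor product. The monomial $w_I$ occurs in $x_I$ with coefficient one. For every other $w_J$ occurring in $x_I$, either $|J|>|I|$, or $|J|=|I|$ and the elements of $J$ have a smaller sum than those of $I$. The matrix of coefficients indexed by admissible $I,J$ is thus unitriangular for a suitable order. Hence the $x_I$ span a direct summand of rank $\binom nk$, which must be the whole module of invariants.
\end{proof}

\section{Arbitrary reductive groups}

\begin{proposition}\label{prop:reductive}
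Let $L$ be a lattice and let $G\subseteq\GL(L_\Q)$ be reductive. There are positive integers $N,n_0$ such that, for every $m$, the algebra $\cE_m^G\ot\Z[1/N]$ is generated by multihomogeneous elements of degree at most $n_0$.
\end{proposition}

\begin{proof}
By Hilbert's theorem, $(\cC_\Q)^G$ has a finite set of homogeneous generators. By complete reducibility, after clearing denominators we may take them of the form $\pi(y_i)$ with $y_i\in(\ext^{\lambda_i})^G$. Let $B\subseteq\cC^G$ be the subring generated by the $\pi(y_i)$.

We use the generic freeness lemma of Hochster and Roberts \cite[Lemma 8.1]{HR}. It implies that, for an inclusion $B\subseteq\cC$ of finitely generated commutative rings, the group $\cC/B$ becomes free over $\Z[1/N]$ for some $N$. Its subgroup $\cC^G/B$ is a torsion group, so it vanishes after inverting $N$. Apply Theorem~\ref{thm:lift}, and let $n_0$ bound the degrees of the $y_i$.
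\end{proof}

For commuting vector variables over fields of large characteristic, a degree bound independent of $m$ was obtained by Derksen and Makam \cite{DM}.

\part{Algebraic cycles}

\section{Products of abelian varieties}

\subsection{Principal polarizations}

\begin{definition}\label{def:block}
A \emph{block} is an abelian variety of one of the following kinds.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item A power $A^m$ of a principally polarized abelian variety whose Hodge group is the full symplectic group.
\item A power $A^m$ of a principally polarized surface for which $\End(A)\ot\Q$ is a real quadratic field or $\Q\times\Q$.
\item A product of isogenous elliptic curves without complex multiplication, belonging to at most three isomorphism classes.
\item A product of isogenous elliptic curves with complex multiplication.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:divpol}
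For any abelian variety $A$, the polarizations of an element of $\Div(A^k)$ lie in $\Div(A^m)$.
\end{lemma}

\begin{proof}
The map $\ext(1\ot u)$ is a ring homomorphism, so it is enough to consider $D^{[j]}$ for a divisor class $D$. Its image is $(\sum_\alpha u^\alpha D_\alpha)^{[j]}$. The $D_\alpha$ are integral invariants of degree two, hence divisor classes. Now expand by \eqref{eq:binom}.
\end{proof}

For elliptic curves $E_i$, write $L_i=H^1(E_i,\Z)$ and let $\delta_i$ be the class of a point of $E_i$. The K\"unneth formula is a decomposition of integral Hodge structures
\begin{equation}\label{eq:kunneth}
 H^*(E_1\times\dots\times E_n,\Z)=\bigoplus_{S\cap S'=\emptyset}\ \Bigl(\bigotimes_{i\in S}L_i\Bigr)\prod_{j\in S'}\delta_j .
\end{equation}

\begin{theorem}\label{thm:main}
Let $X$ be a product of blocks, with no nonzero homomorphisms between different blocks. Then
\[
 \Hdg(X)=\Div(X).
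\]
The integral Hodge conjecture holds for $X$ in all codimensions if and only if, in each block $A^m$ of kind \textnormal{(a)}, the minimal class of $A$ is algebraic.
\end{theorem}

\begin{proof}
Assume first that $X$ is a single block.

In case (a) we have $\theta_k=\theta^{[k]}$. The equality follows from \eqref{eq:hdg}, Proposition~\ref{prop:sp} and Lemma~\ref{lem:divpol}.

In case (b) we use Proposition~\ref{prop:rm}. The invariants in $\ext^2L$ are divisor classes, and $\ext^4L$ is generated by $\theta^{[2]}$. As $\theta$ is principal, multiplication by $\theta$ is an equivariant isomorphism $L\to\ext^3L$. Thus an invariant in $\ext^3L\ot L$ is a product of two divisor classes on $A^2$. Lemma~\ref{lem:divpol} applies again.

In case (c), $X$ is a factor of some $(E_1\times E_2\times E_3)^m$. By Proposition~\ref{prop:three} the Hodge ring of this power is generated by divisors, and it surjects onto $\Hdg(X)$ by restriction.

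In case (d), isogenies identify the $L_i$ with lattices in one rational plane $V$, and the Hodge group is a maximal torus of $\SL(V)$. By \eqref{eq:kunneth} and Proposition~\ref{prop:torus}, the Hodge ring is generated by divisors.

Now let $X=X_1\times\dots\times X_t$. A power of a block is a block, so each $X_i$ has property (D). Blocks of kinds (a)--(c) have no factor of type IV, and those of kind (d) are of CM type. By Theorem~\ref{thm:IH}, the Hodge group of $X$ is the product of those of the $X_i$. Therefore $\Hdg(X)$ and $\bigotimes_i\Hdg(X_i)$ have the same rational span. Both are direct summands of $H^*(X,\Z)$, so they are equal. This proves $\Hdg(X)=\Div(X)$.

If the minimal classes are algebraic, the conjecture for $X$ follows from Theorem~\ref{thm:BdGF}. Conversely, the conjecture passes from $X$ to its factors.
\end{proof}

\begin{corollary}\label{cor:jac}
Let $J_1,\dots,J_s$ be pairwise non-isogenous Jacobians with full symplectic Hodge group, for instance those of very general curves of any genera. Let $E_1,\dots,E_n$ be any elliptic curves with complex multiplication. Then the integral Hodge conjecture holds in all codimensions for
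\[
 J_1^{m_1}\times\dots\times J_s^{m_s}\times E_1\times\dots\times E_n .
\]
\end{corollary}

An abelian variety of dimension $g\ge2$ and Picard number $g^2$ is isomorphic to a product of elliptic curves with complex multiplication \cite{Lange}. The conjecture therefore holds for all such varieties. By \cite{EGFS}, the Jacobians in the corollary cannot be replaced by very general principally polarized abelian varieties.

\subsection{Other polarizations}

\begin{theorem}\label{thm:nonprincipal}
Let $A$ be an abelian variety of dimension $g$ with full symplectic Hodge group and a polarization of any type.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If the integral Hodge conjecture holds for $A\times A$, then it holds for every power of $A$.
\item It holds over $\Z[1/(2g)!]$ for every power of $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:sp}, we need only consider the polarizations of the $\theta_k$. For $u\in\Z^m$, the value of the series \eqref{eq:series} at $y=\theta_k$ is the pull-back of $\theta_k$ under the map $A^m\to A$, $(x_i)\mapsto\sum u_ix_i$. Its coefficients are the K\"unneth components of the pull-back under the sum map.

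(i) The hypothesis makes the $\theta_k$ algebraic, and also the K\"unneth projectors of $A$. The K\"unneth projectors of $A^m$ are products of those of $A$, and the claim follows.

(ii) With the notation of \eqref{eq:type}, let $L'$ be spanned by $L$ and the $(d_i/d_k)e_i$ for $i\le k$. The inclusion $L\subseteq L'$ is induced by an isogeny $\varphi:A'\to A$ of degree $d_k^k/(d_1\cdots d_k)$. The class $\theta/d_k$ is integral on $A'$, so it is a divisor class there. Hence
\[
 \varphi_*\bigl((\theta/d_k)^k\bigr)=k!\,\theta_k
\]
is algebraic. The series has degree at most $2g$ in each $u_i$. By Lagrange interpolation, its coefficients are $\Z[1/(2g)!]$-linear combinations of its values on $\{0,\dots,2g\}^m$.
\end{proof}

\section{Elliptic curves in positive characteristic}
Let $X$ be defined over $\Fb_p$ and let $\ell\ne p$. A \emph{Tate class} is an element of $H^{2k}(X,\Z_\ell(k))$ fixed by the Frobenius of some finite field of definition.

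\begin{theorem}\label{thm:tate}
Let $X$ be any product of elliptic curves over $\Fb_p$. Then every Tate class on $X$ is a $\Z_\ell$-linear combination of products of divisor classes. In particular, the integral Tate conjecture holds for $X$ in all codimensions.
\end{theorem}

\begin{proof}
In degree two this follows from Tate's theorem \cite{Tate}, since by the Kummer sequence the divisor classes span a direct summand. Spiess \cite{Spiess} proved that, with coefficients in $\Q_\ell$, the Tate classes on $X$ are generated by divisors.

Group the curves by isogeny class, so that $X=\prod X_j$. Every divisor class on $X$ is a sum of divisor classes from the $X_j$. The ring of Tate classes on $X$ is therefore the tensor product of those of the $X_j$ over $\Q_\ell$. Both sides are direct summands, so this also holds over $\Z_\ell$. We may thus assume that all the curves are isogenous.

If they are supersingular, every class of degree two is a Tate class, and these classes generate the even part of the exterior algebra.

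If they are ordinary, identify the groups $H^1(E_i,\Z_\ell)$ with lattices $L_i$ in one plane $V$ over $\Q_\ell$. The ratio of the two eigenvalues of Frobenius on $V$ is not a root of unity. So the Tate classes in $\bigotimes_{i\in S}L_i$, suitably twisted, are the invariants of the maximal torus of $\SL(V)$ commuting with Frobenius. The K\"unneth formula and Proposition~\ref{prop:torus} complete the proof.
\end{proof}

\section{Powers of an arbitrary variety}
If the rational Hodge conjecture holds for $Y^m$, then $\Hdg(Y^m)/\Alg(Y^m)$ is finite. A priori, new primes could keep appearing in its order as $m$ grows. This does not happen.

\begin{theorem}\label{thm:uniform}
Let $Y$ be a variety all of whose powers satisfy the rational Hodge conjecture. There is an integer $N\ge1$ such that the integral Hodge conjecture holds over $\Z[1/N]$ for every power of $Y$.
\end{theorem}

\begin{proof}
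Let $L$ be the quotient of $H^*(Y,\Z)$ by its torsion, and let $G$ be the Hodge group. Take $N,n_0$ as in Proposition~\ref{prop:reductive}. Enlarge $N$ so that it kills the torsion of $H^*(Y,\Z)$ and the finite groups $\Hdg(Y^n)/\Alg(Y^n)$ for $n\le n_0$. Put $R=\Z[1/N]$. Then
\[
 \Hdg(Y^m)\ot R=(L^{\ot m})^G\ot R .
\]

The lattice $L^{\ot m}$ is the multilinear part of $\cE_m$. By Proposition~\ref{prop:reductive}, its invariants are spanned over $R$ by tensor products of invariants placed on disjoint sets of at most $n_0$ factors. Since $G$ preserves cohomological degree, each of these invariants may be taken in a single K\"unneth component. Such a tensor product is then, up to sign, a cup product of Hodge classes pulled back from powers $Y^n$ with $n\le n_0$. By the choice of $N$, it lies in $\Alg(Y^m)\ot R$.
\end{proof}

The hypothesis holds, for example, for every abelian variety of dimension at most three \cite{MZ}. Proofs of it for CM abelian varieties and for K3 surfaces are given in the recent preprints \cite{OA1,OA2}, which we do not use.

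\section{Moduli spaces of vector bundles}
Let $C$ be a curve of genus $g\ge2$, with Jacobian $J$. For coprime $r\ge1$ and $d$, let $M$ be the moduli space of stable bundles of rank $r$ and degree $d$, with or without fixed determinant. It is smooth, projective and irreducible, and it carries a universal bundle. We pass from $J^r$ to $M$ through the spaces of matrix divisors of \cite{BGL}, which del Ba\~no \cite{dB} used to study the rational motive of $M$.

\subsection{Symmetric products}

\begin{lemma}\label{lem:sym}
If the integral Hodge conjecture holds for $J^r$ over $R$, then it holds over $R$ for every product $C^{(n_1)}\times\dots\times C^{(n_r)}$ of symmetric powers.
\end{lemma}

\begin{proof}
Let $a:C^{(n)}\to J$ be the Abel--Jacobi map, and let $\eta$ be the class of the divisor $C^{(n-1)}$. By Macdonald's theorem \cite[(6.3)]{Mac} (see also \cite{Gugnin}),
\[
 H^*(C^{(n)},\Z)=\bigoplus_{i+q\le n}\eta^q\,a^*H^i(J,\Z),
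\]
and each summand is isomorphic to $H^i(J,\Z)$. Indeed, $\eta$ and $a^*H^1(J,\Z)$ generate the ring. Macdonald's relations rewrite each monomial with $i+q>n$ in terms of monomials with smaller $i+q$, and the number of remaining monomials is the total Betti number.

This is a decomposition of integral Hodge structures. By the K\"unneth formula, a Hodge class on the product is a sum of terms $\eta_1^{q_1}\cdots\eta_r^{q_r}\,a^*\gamma$ with $\gamma\in\Hdg(J^r)$.
\end{proof}

\subsection{Matrix divisors}
Tensoring with a line bundle, we may assume that $d=-n$ with
\begin{equation}\label{eq:large}
 n/r>2g-2+t,\qquad t:=\dim M+1 .
\end{equation}
Let $Q'$ be the Quot scheme of subsheaves $F\subseteq\cO_C^{\oplus r}$ of colength $n$. It is smooth and projective. Let $\mathbb G_m$ act with distinct weights on the $r$ summands. The fixed points are the subsheaves $\bigoplus_j\cO_C(-D_j)$, and the fixed components are the products $C^{(n_1)}\times\dots\times C^{(n_r)}$ with $\sum n_j=n$ \cite{BGL}.

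If the determinant is not fixed, put $Q=Q'$. If it is fixed, let $Q$ be the corresponding fibre of $\det:Q'\to\Pic^{-n}(C)$.

\begin{lemma}\label{lem:quot}
The scheme $Q$ is smooth. If the integral Hodge conjecture holds for $J^r$ over $R$, then it holds for $Q$ over $R$.
\end{lemma}

\begin{proof}
By \eqref{eq:large}, every fixed component of $Q'$ has some $n_j\ge2g-1$. The map $C^{(n_j)}\to\Pic^{n_j}(C)$ is then the projectivization of a vector bundle. So the differential of $\det$ is surjective at every fixed point. The locus where it is not surjective is closed, $\mathbb G_m$-stable and without fixed points, hence empty. Thus $Q$ is smooth.

When the determinant is fixed, each fixed component of $Q$ is the projectivization of a vector bundle over $\prod_{i\ne j}C^{(n_i)}$. In both cases, Lemma~\ref{lem:sym} gives the conjecture for all fixed components of $Q$.

The integral Chow motive of a smooth projective variety with a $\mathbb G_m$-action is a direct sum of Tate twists of the motives of its fixed components \cite[\S3]{Brosnan}. Such an isomorphism identifies both the Hodge classes and the algebraic classes, and the lemma follows.
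\end{proof}

\subsection{Stable bundles}

\begin{theorem}\label{thm:moduli}
If the integral Hodge conjecture holds for $J^r$ over $R$, then it holds for $M$ over $R$. In particular, if $J$ has full symplectic Hodge group, as it does for very general $C$, then the integral Hodge conjecture holds for $M$ in all codimensions, for all coprime $r$ and $d$.
\end{theorem}

\begin{proof}
By \eqref{eq:large} and stability, $H^1(C,F^*(-D))=0$ for every $F\in M$ and every effective divisor $D$ of degree at most $t$. Hence the spaces $\Hom(F,\cO_C^{\oplus r})$ form a vector bundle on $M$. Let $\rho:P\to M$ be its projectivization, and let $P^0\subseteq P$ be the open set of injective maps.

Fix distinct points $x_1,\dots,x_t\in C$. The same vanishing shows that the evaluation map
\[
 \Hom(F,\cO_C^{\oplus r})\longrightarrow\bigoplus_{i=1}^t\Hom(F_{x_i},\C^r)
\]
is surjective. A map which is not injective has zero determinant at every $x_i$. So $P\setminus P^0$ has codimension at least $t$, and
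\begin{equation}\label{eq:inj}
 H^{2k}(P,R)\longrightarrow H^{2k}(P^0,R)\quad\text{is injective for }k\le\dim M .
\end{equation}

Sending a map to its image defines a morphism from $P^0$ to the open set $Q^s\subseteq Q$ of stable subsheaves. It is bijective, because a stable bundle has only scalar automorphisms. Both spaces are smooth, so it is an isomorphism. We identify $P^0$ with $Q^s$.

Let $\alpha\in\Hdg(M)\ot R$ have degree $2k$, with $k\le\dim M$. Let $\Gamma\subseteq Q\times M$ be the closure of the graph of $\rho:Q^s\to M$. The correspondence $\Gamma$ sends $\alpha$ to a class $\Gamma^*\alpha\in\Hdg(Q)\ot R$, whose restriction to $Q^s$ is $\rho^*\alpha$. By Lemma~\ref{lem:quot}, it is the class of a cycle $Z$ with coefficients in $R$.

Restrict $Z$ to $Q^s=P^0$, and let $Z'$ be the closure of this restriction in $P$. The classes $[Z']$ and $\rho^*\alpha$ agree on $P^0$, so they are equal by \eqref{eq:inj}. If $h$ is the relative hyperplane class and $e$ is the relative dimension of $\rho$, then
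\[
 \alpha=\rho_*(h^e\cdot[Z'])
\]
is algebraic. The last assertion follows from Corollary~\ref{cor:jac}.
\end{proof}

The integral conjecture holds in the same way for every curve whose Jacobian is as in Theorem~\ref{thm:main}. Theorem~\ref{thm:uniform} gives a statement for other curves.

\begin{corollary}
Assume that the rational Hodge conjecture holds for all powers of $J$, as it does when $g\le3$. There is an integer $N$, depending only on $C$, such that the integral Hodge conjecture holds over $\Z[1/N]$ for all the spaces $M$.
\end{corollary}

\section{A remaining problem}
Among products of complex elliptic curves, Theorem~\ref{thm:main} leaves out those with four or more isogenous, pairwise non-isomorphic factors without complex multiplication. For these the equality $\Hdg=\Div$ can fail.

\begin{example}
Let $E$ have no complex multiplication, put $L=H^1(E,\Z)$, and let $p\ge3$ be a prime. Choose $v_1,\dots,v_4\in L$ spanning four distinct lines modulo $p$. The lattices $L_i=\Z v_i+pL$ correspond to curves $E_i$ isogenous to $E$.

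Over $\Z_p$, the invariants in $L_i\ot L_j$ for $i\ne j$ are generated by
\[
 \omega_{ij}=p^2\,v_i\ot v_j-(pv_j)\ot(pv_i).
\]
Modulo $p$ this element lies in the line $(pL/pL_i)\ot(pL/pL_j)$. Hence $\omega_{12}\omega_{34}$, $\omega_{13}\omega_{24}$ and $\omega_{14}\omega_{23}$ span only a line modulo $p$. By \eqref{eq:binom}, these three products span the part of $\Div(E_1\times\dots\times E_4)\ot\Z_p$ lying in $L_1\ot\dots\ot L_4\ot\Z_p$. But the Hodge classes there form a direct summand of rank two.
\end{example}

The missing classes in this example come from abelian subvarieties, as the proof of the next theorem shows.

\begin{theorem}\label{thm:two}
Let $X$ be any product of $n$ complex elliptic curves. The integral Hodge conjecture holds on $X$ for cycles of codimension two and for cycles of dimension two. If $n\le5$, it holds in all codimensions.
\end{theorem}

\begin{proof}
In each of these cases, only summands of \eqref{eq:kunneth} with $|S|\le4$ are involved. By Theorem~\ref{thm:main}, we may assume that $X$ is a product of four isogenous curves without complex multiplication. Write $H^1(X,\Q)=V\ot\Q^4$, with $L_i\subset V$. We must show that every $\SL(V)$-invariant in $L_1\ot\dots\ot L_4$ is algebraic.

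For a plane $W\subset\Q^4$, put $P=(V\ot W)\cap\bigoplus_iL_i$. This is a Hodge substructure of rank four, so it is the first cohomology of a quotient surface of $X$. A generator $c(W)$ of $\ext^4P$ is, up to sign, the pull-back of the class of a point. The K\"unneth projectors of an elliptic curve are algebraic. Hence the component $c'(W)\in L_1\ot\dots\ot L_4$ of $c(W)$ is algebraic.

Let $e,f$ be a basis of $V$. The invariants in $V^{\ot4}$ form a plane, on which the coefficients of $e_1e_2f_3f_4$ and $e_1f_2e_3f_4$ are coordinates. Up to fixed signs and a common nonzero factor, these coordinates of $c'(W)$ are the products $p_{12}p_{34}$ and $p_{13}p_{24}$ of Pl\"ucker coordinates of $W$. If $W$ is spanned by $(1,0,1,1)$ and $(0,1,a,b)$, these products are $b-a$ and $-a$. So every rational line of invariants is spanned by some $c'(W)$.

Fix such a line and a prime $p$. Among the planes $W$ for which $c'(W)$ spans this line, choose one for which $c'(W)$ is divisible by the smallest power of $p$. We claim that it is not divisible by $p$.

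Suppose that it is. Choosing a basis of each $L_i$ gives four pairs of linear forms on $P/pP$. The coefficients of $c'(W)$ modulo $p$ are the determinants obtained by taking one form from each pair, so every such choice is dependent. By Rado's theorem on independent transversals \cite{Rado}, there is $S\subseteq\{1,2,3,4\}$ such that the projection
\[
 P/pP\longrightarrow\bigoplus_{i\in S}L_i/pL_i
\]
has rank $h<|S|$. Choose a basis of $P$ in which $4-h$ vectors reduce into the kernel of this projection.

Let $\sigma$ be the diagonal automorphism of $\Q^4$ which divides the coordinates in $S$ by $p$. It sends those $4-h$ vectors to integral vectors, and $p\sigma$ sends the other $h$ basis vectors to integral vectors. Thus $p^h\sigma(c(W))$ is an integer multiple of $c(\sigma W)$. Its component in $L_1\ot\dots\ot L_4$ is $p^{h-|S|}c'(W)$. So $c'(\sigma W)$ spans the same line and is divisible by a smaller power of $p$, a contradiction.

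The algebraic classes on our line thus form a subgroup of an infinite cyclic group which, for every $p$, contains an element not divisible by $p$. It is therefore the whole group.
\end{proof}

For $2k$ curves, the same construction attaches an algebraic class to every $k$-dimensional subspace $W\subset\Q^{2k}$. For large $k$ these classes no longer meet every line of invariants. We do not know whether they always generate the lattice of invariants. A positive answer would prove the integral Hodge conjecture for all products of complex elliptic curves.

\end{document}
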